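\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\shH}{\mathcal{H}}
\newcommand{\shK}{\mathcal{K}}
\newcommand{\shJ}{\mathcal{J}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tX}{\widetilde{X}}

\begin{document}

\title[Smooth geodesic rays and Donaldson's conjecture]{Imaginary time flows and a counterexample to Donaldson's conjecture on smooth geodesic rays}
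\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Donaldson conjectured in 1999 that a K\"ahler class has no constant scalar curvature (cscK) metric exactly when its space of K\"ahler potentials contains a geodesic ray along which the K-energy does not increase. Chen and Cheng proved this with weak geodesic rays in place of smooth ones.

In this paper, we show that the statement for smooth rays is false. We regard a smooth ray as a family of complex structures $J_t$ on a fixed symplectic manifold, generated by an imaginary time flow. We prove that (i) if the K-energy is bounded along the ray, then $J_t$ degenerates at a sublinear rate almost everywhere, which forces quasi-plurisubharmonic functions to concentrate, and (ii) in every dimension $n\ge4$ there is a polarized manifold with no holomorphic vector fields and no cscK metric on which the K-energy grows at least linearly along every nontrivial smooth geodesic ray.
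\end{abstract}

\textbf{MSC 32Q15 32Q26 53C55 53D20}

\section{Introduction}

The space of K\"ahler potentials of a compact K\"ahler manifold $(X,\omega,J)$ of complex dimension $n$ is
$$\shH=\{\varphi\in C^\infty(X,\RR)\mid \omega_\varphi=\omega+\ddb\varphi>0\}.$$
It carries the $L^2$ metric of Mabuchi, Semmes and Donaldson \cite{Ma,Se,Do}. A \emph{smooth geodesic ray} is a function $\varphi\in C^\infty(X\times[0,\infty))$ with $\varphi_t\in\shH$ for all $t$ and
$$\ddot\varphi_t=|\partial\dot\varphi_t|^2_{\omega_{\varphi_t}}.$$
It is \emph{nontrivial} if $\dot\varphi_0$ is not constant. The K-energy $\shK:\shH\to\RR$ is convex along such rays, and its critical points are the cscK metrics. A basic question is whether the absence of a critical point is always witnessed by a ray. We recall Donaldson's prediction \cite[Conjecture 12]{Do} in the form given in \cite{CC}.

\begin{conjecture}\label{conj}
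If $X$ has no nonzero holomorphic vector field, the following are equivalent.
\begin{enumerate}
\item The class $[\omega]$ contains no cscK metric.
\item There is a nontrivial geodesic ray in $\shH$ along which $\shK$ is non-increasing.
\item Such a ray issues from every point of $\shH$.
\end{enumerate}
\end{conjecture}

Chen and Cheng \cite{CC} proved the version in which $\shH$ is replaced by its finite energy completion. Darvas and Lu \cite{DL} proved a uniform version for rays with bounded Laplacian. For polarized manifolds, Trusiani \cite{Tr} has recently shown that a uniform inequality on test configurations suffices for existence. None of these results produces a ray in $\shH$, so they leave the implication $(1)\Rightarrow(2)$ undecided for smooth rays. We show that it fails.

Our starting point is the work of Leung and Wang \cite{LW}. On a K\"ahler manifold with a torus action, they keep the symplectic form fixed and move the complex structure by the imaginary time flow of a strictly convex function of the moment map. The resulting structures $J_t$ form a smooth geodesic ray. As $t\to\infty$ their polarizations acquire real directions, and holomorphic sections of a given regular weight concentrate on a level set of the moment map. We use this idea twice. Flows of convex functions of a moment map give the minimizing sequence in our example. More importantly, every smooth ray is an imaginary time flow, even without symmetry, and we control it by measuring how fast $J_t$ degenerates. Our setting is the following.

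\begin{enumerate}
\item[$(*):$] $(X,\omega,J)$ is a compact connected K\"ahler manifold of dimension $n$, and $\{\varphi_t\}_{t\ge0}$ is a smooth geodesic ray. We put $h=\dot\varphi_0$ and let $\nu_t$ be the probability measure proportional to $\omega_{\varphi_t}^n$.
\end{enumerate}

Let $J_t$ be the complex structures given by the imaginary time flow of $h$ (see Proposition \ref{prop-flow}). Put $g_t=\omega_{\varphi_0}(\cdot,J_t\cdot)$, and let $\Lambda_t(m)$ be the largest eigenvalue of $g_t$ with respect to $g_0$ at $m\in X$. In the rays of \cite{LW}, $\Lambda_t$ grows linearly. We first show that this is the fastest possible rate, and that a bounded K-energy excludes it.

\begin{theorem}(Theorem \ref{thm-rate})
Under the assumption $(*)$, $\Lambda_t(m)/t$ is non-increasing in $t>0$ for every $m$. If $\shK(\varphi_t)$ is bounded, then $\Lambda_t/t\to0$ almost everywhere.
\end{theorem}

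Sublinear degeneration implies a concentration property.

\begin{theorem}(Theorem \ref{thm-conc})
Under the assumption $(*)$, suppose that $\shK(\varphi_t)$ is bounded. Let $w_t$, $t\ge1$, be Lipschitz functions with $\ddb w_t\ge-C\omega$ and $|w_t|\le Ct$. Then
$$\int_X\Big|w_t-\int_Xw_t\,d\nu_t\Big|\,d\nu_t=o(t).$$
\end{theorem}

For a fiber bundle $X\to B$ and a function $\varphi$ on $X$, let $\varphi^+$ be the function whose value on each fiber is the maximum of $\varphi$ over that fiber.

\begin{theorem}(Theorem \ref{thm-base} and Corollary \ref{cor-hyp})
Under the assumption $(*)$, suppose that $\shK(\varphi_t)$ is bounded and that $X$ is a locally trivial holomorphic fiber bundle over a Kobayashi hyperbolic K\"ahler manifold. Then
$$\int_X\varphi_t^+\,d\nu_t=\sup\varphi_t+o(t).$$
In particular, if $X$ itself is Kobayashi hyperbolic, then the ray is trivial.
\end{theorem}

We apply these results to an explicit $\PP^1$-bundle and obtain our main theorem.

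\begin{theorem}(Theorem \ref{thm-main})
For every $n\ge4$ there is a projective manifold $X$ of dimension $n$ with a K\"ahler class in $2\pi H^2(X,\mathbb{Q})$ such that:
\begin{enumerate}
\item $X$ has no nonzero holomorphic vector field;
\item the class contains no cscK metric;
\item every nontrivial smooth geodesic ray satisfies $\lim_{t\to\infty}\shK(\varphi_t)/t>0$.
\end{enumerate}
Hence Conjecture \ref{conj} is false for smooth rays.
\end{theorem}

In these examples the K-energy is bounded below. We make no claim about classes in which it is unbounded below, or about dimensions two and three.

Smooth rays were constructed by Arezzo and Tian \cite{AT} and by Sun \cite{Su} for degenerations with smooth central fiber. Non-smooth solutions were found by Lempert and Vivas \cite{LV} for geodesic segments, by Song and Zelditch \cite{SZ} for toric test configurations, and by Ross and Witt Nystr\"om \cite{RWN} for the Dirichlet problem over the disc. Those results concern solutions with prescribed data, whereas here the initial point and the direction are both arbitrary.

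Several of our tools come from earlier work. Imaginary time flows were developed by Mour\~ao and Nunes \cite{MN}. The Schwarz lemma along Monge--Amp\`ere leaves goes back to Burns \cite{Bu}, and Berndtsson \cite{Be} studied smooth geodesics defined for all real times. Our bundle is modeled on those of Koiso and Sakane \cite{KS}. Classes whose extremal polynomial has a repeated root were studied by Apostolov, Calderbank, Gauduchon and T{\o}nnesen-Friedman \cite{ACGT}. The way we bound the K-energy below follows Chen \cite{C2} and Tosatti \cite{To}, and the last step adapts Tian's $\alpha$-invariant argument \cite{Ti}.

\section{Preliminaries}

\subsection{Energy functionals}
Put $V=\int_X\omega^n$, $\nu_\varphi=V^{-1}\omega_\varphi^n$ and $\nu_\omega=V^{-1}\omega^n$. The scalar curvature is $S(\omega)=\tr_\omega\Ric(\omega)$, with average $\bar S$. For a closed real $(1,1)$-form $\chi$, put $\bar\chi=\int\tr_\omega\chi\,d\nu_\omega$. The functionals $E$, $\shJ_\chi$ and $\shK$ vanish at $0$ and have differentials
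$$\int\dot\varphi\,d\nu_\varphi,\qquad \int\dot\varphi\,(\tr_{\omega_\varphi}\chi-\bar\chi)\,d\nu_\varphi,\qquad -\int\dot\varphi\,(S(\omega_\varphi)-\bar S)\,d\nu_\varphi$$
respectively. Explicitly,
$$E(\varphi)=\frac1{(n+1)V}\sum_{j=0}^n\int\varphi\,\omega^j\wedge\omega_\varphi^{n-j},\qquad
\shJ_\chi(\varphi)=\frac1V\sum_{j=0}^{n-1}\int\varphi\,\chi\wedge\omega^j\wedge\omega_\varphi^{n-1-j}-\bar\chi E(\varphi).$$
We also set
$$\Ent(\varphi)=\int\log\frac{\omega_\varphi^n}{\omega^n}\,d\nu_\varphi,\qquad I^+(\varphi)=\sup\varphi-\int\varphi\,d\nu_\varphi.$$

\begin{lemma}\label{lem-energy}
We have $I^+(\varphi)\ge\sup\varphi-E(\varphi)$. If $-K_0\omega\le\chi\le K_0\omega$, then $|\shJ_\chi|\le2nK_0I^+$.
\end{lemma}

\begin{proof}
Both statements are unchanged by adding a constant to $\varphi$, so assume $\sup\varphi=0$. Integration by parts shows that $V^{-1}\int\varphi\,\omega^j\wedge\omega_\varphi^{n-j}$ is non-decreasing in $j$. All these numbers therefore lie in $[-I^+(\varphi),0]$. Since $|\bar\chi|\le nK_0$, both claims follow.
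\end{proof}

We use the following known results. Here $d$ is the distance of the metric $\int\dot\varphi^2d\nu_\varphi$ on $\shH$.

\begin{theorem}\label{thm-known}
\begin{enumerate}
\item[(a)] \cite{C1,Ti} $\shK=\Ent+\shJ_{-\Ric(\omega)}$.
\item[(b)] \cite{C1} If $\chi\ge0$, then $\shJ_\chi$ is convex along the $C^{1,1}$ geodesics joining points of $\shH$. Consequently $\shJ_\chi\ge0$ if in addition $\tr_\omega\chi$ is constant.
\item[(c)] \cite{C2,BB} For $\varphi,\rho\in\shH$,
$$\shK(\varphi)\ge\shK(\rho)-d(\varphi,\rho)\,\|S(\omega_\rho)-\bar S\|_{L^2(\nu_\rho)}.$$
\item[(d)] \cite{BDL} If $X$ has no nonzero holomorphic vector field and $[\omega]$ contains a cscK metric, then $\shK(\varphi)\ge c(\sup\varphi-E(\varphi))-C$ on $\shH$ for some $c,C>0$.
\end{enumerate}
\end{theorem}

\subsection{Geodesic rays as imaginary time flows}
Let $\HH=\{\zeta=t+ir\mid t\ge0\}$. Under the assumption $(*)$, regard $\varphi$ as a function on $X\times\HH$. The geodesic equation says that $\omega+\ddb\varphi$ is semipositive of rank $n$ there. Its kernel is spanned by $\partial_\zeta+v_t$, where $v_t$ is $-\frac12$ times the $(1,0)$-gradient of $\dot\varphi_t$ with respect to $\omega_{\varphi_t}$. Transport along the leaves of this kernel gives the following standard description.

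\begin{proposition}\cite{Ma,Se,Do}\label{prop-flow}
Under the assumption $(*)$, there is a smooth family of diffeomorphisms $\psi_\zeta$ of $X$, $\zeta\in\HH$, with $\psi_0=\mathrm{id}$ and the following properties.
\begin{enumerate}
\item[(i)] For each $m$, the map $\zeta\mapsto\psi_\zeta(m)$ is holomorphic, with derivative $v_t(\psi_\zeta(m))$.
\item[(ii)] $\psi_\zeta^*\omega_{\varphi_t}=\omega_{\varphi_0}$ and $\dot\varphi_t\circ\psi_\zeta=h$.
\item[(iii)] $\psi_{\zeta+ir}=\psi_\zeta\circ\psi_{ir}$, and $\psi_{ir}$ is the Hamiltonian flow of a constant multiple of $h$.
\item[(iv)] With $J_\zeta=\psi_\zeta^*J$, there is a universal constant $c_0>0$ such that
$$\frac{d^2}{dt^2}\shK(\varphi_t)=c_0\int_X|\partial_tJ_t|^2_{g_t}\,d\nu_0.$$
\end{enumerate}
\end{proposition}

Part (iv) is Mabuchi's formula $\frac{d^2}{dt^2}\shK=4\int|\bar\partial v_t|^2d\nu_t$, because $\partial_tJ_t$ is the pull-back of the Lie derivative of $J$ along $v_t+\bar v_t$.

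By (i) and (ii), if $m$ is a critical point of $h$, then $\psi_\zeta(m)=m$ for all $\zeta$. Also $\min h\le\dot\varphi_t\le\max h$ and $\frac d{dt}E(\varphi_t)=\int h\,d\nu_0$. Hence
\begin{equation}\label{eq-sup}
\sup\varphi_t=t\max h+O(1),\qquad \osc\varphi_t\le t\osc h+O(1),
\end{equation}
and Lemma \ref{lem-energy} gives
\begin{equation}\label{eq-I}
I^+(\varphi_t)\ge t\Big(\max h-\int h\,d\nu_0\Big)-O(1).
\end{equation}
The coefficient of $t$ in \eqref{eq-I} is positive when the ray is nontrivial.

\subsection{Compatible complex structures}\label{sec-siegel}
Choose unitary coordinates $z$ on $(T_mX,\omega_{\varphi_0},J)$. A linear complex structure $J'$ compatible with $\omega_{\varphi_0}$ has its $(1,0)$-forms spanned by the entries of $dz+Z\,d\bar z$, for a unique symmetric matrix $Z$ of operator norm $\|Z\|<1$. After a unitary change of coordinates, $Z$ is diagonal with entries $\sigma_a\in[0,1)$. The eigenvalues of $\omega_{\varphi_0}(\cdot,J'\cdot)$ with respect to $g_0$ are then $\big(\frac{1+\sigma_a}{1-\sigma_a}\big)^{\pm1}$. The largest one is $\frac{1+\|Z\|}{1-\|Z\|}$.

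\section{Main results}

In the first three subsections we work under the assumption $(*)$. From Subsection \ref{sec-example} on we treat a particular manifold.

\subsection{The rate of degeneration of $J_t$}

\begin{theorem}\label{thm-rate}
Under the assumption $(*)$, $\Lambda_t(m)/t$ is non-increasing in $t>0$ for every $m$. If $\shK(\varphi_t)$ is bounded, then $\Lambda_t/t\to0$ almost everywhere.
\end{theorem}

\begin{proof}
Fix $m$, and let $Z_\zeta$ be the matrix of $J_\zeta(m)$ as in Subsection \ref{sec-siegel}. If $z'$ are holomorphic coordinates near $\psi_\zeta(m)$, then $d(z'\circ\psi_\zeta)=a_\zeta\,dz+b_\zeta\,d\bar z$ at $m$. The matrices $a_\zeta,b_\zeta$ are holomorphic in $\zeta$ by Proposition \ref{prop-flow}(i). So $Z_\zeta=a_\zeta^{-1}b_\zeta$ is holomorphic in $\zeta$.

Let $0<t_1<t_2$. Choose unit vectors $\xi,\eta$ with $|\xi^TZ_{t_2}\eta|=\|Z_{t_2}\|$. The function $\xi^TZ_\zeta\eta$ maps the open half-plane holomorphically to the unit disc. The hyperbolic distance from $t_1$ to $t_2$ in the half-plane is $\log(t_2/t_1)$, and that from $0$ to $z$ in the disc is $\log\frac{1+|z|}{1-|z|}$. The Schwarz--Pick lemma gives
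$$\log\Lambda_{t_2}(m)\le\log\Lambda_{t_1}(m)+\log(t_2/t_1).$$
This is the first claim. Put $\tau(m)=\lim_{t\to\infty}\Lambda_t(m)/t$.

Suppose that $k(t)=\shK(\varphi_t)$ is bounded. Since $k$ is convex, $k'\le0$ and $k'(t)\to0$. Thus
$$\int_0^\infty tk''(t)\,dt=k(0)-\lim_{t\to\infty}k(t)<\infty.$$
By Proposition \ref{prop-flow}(iv) and Fubini's theorem,
\begin{equation}\label{eq-finite}
\int_0^\infty t\,|\partial_tJ_t(m)|^2_{g_t}\,dt<\infty\qquad\text{for almost every }m.
\end{equation}
The function $t\mapsto\Lambda_t(m)$ is locally Lipschitz, and $|\partial_t\log\Lambda_t|\le|\partial_tg_t|_{g_t}=|\partial_tJ_t|_{g_t}$. By the Cauchy--Schwarz inequality,
$$\Big(\log\frac{\Lambda_{2T}(m)}{\Lambda_T(m)}\Big)^2\le\log2\int_T^{2T}t\,|\partial_tJ_t(m)|^2_{g_t}\,dt.$$
If $\tau(m)>0$, the left side tends to $(\log2)^2$ as $T\to\infty$, so the integral in \eqref{eq-finite} diverges. Hence $\tau=0$ almost everywhere.
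\end{proof}

\subsection{Concentration of quasi-plurisubharmonic functions}

\begin{theorem}\label{thm-conc}
Under the assumption $(*)$, suppose that $\shK(\varphi_t)$ is bounded. Let $w_t$, $t\ge1$, be Lipschitz functions with $\ddb w_t\ge-C\omega$ and $|w_t|\le Ct$, where $C$ is independent of $t$. Then
$$\int_X\Big|w_t-\int_Xw_t\,d\nu_t\Big|\,d\nu_t=o(t).$$
\end{theorem}

\begin{proof}
The current $\ddb w_t$ has measure coefficients and $w_t$ is Lipschitz, so we may integrate by parts:
$$\int i\partial w_t\wedge\bar\partial w_t\wedge\omega_{\varphi_t}^{n-1}
=-\int(w_t-\inf w_t)\,\ddb w_t\wedge\omega_{\varphi_t}^{n-1}\le CV\osc w_t.$$
Put $\hat w_t=w_t\circ\psi_t$. The map $\psi_t$ is an isometry from $g_t$ to the metric of $\omega_{\varphi_t}$, and it carries $\nu_0$ to $\nu_t$. Therefore $\int|d\hat w_t|^2_{g_t}d\nu_0=O(t)$.

Since $g_t\le\Lambda_tg_0$, we have $|d\hat w_t|_{g_0}\le\Lambda_t^{1/2}|d\hat w_t|_{g_t}$. By Theorem \ref{thm-rate}, $\Lambda_t/t$ is bounded by $\max\Lambda_1$ and tends to $0$ almost everywhere. So $\int\Lambda_t\,d\nu_0=o(t)$, and
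$$\int|d\hat w_t|_{g_0}\,d\nu_0\le\Big(\int\Lambda_t\,d\nu_0\Big)^{1/2}\Big(\int|d\hat w_t|^2_{g_t}\,d\nu_0\Big)^{1/2}=o(t).$$
The $L^1$ Poincar\'e inequality on the fixed manifold $(X,g_0)$ finishes the proof.
\end{proof}

\subsection{Fiber bundles over hyperbolic manifolds}

\begin{theorem}\label{thm-base}
Under the assumption $(*)$, suppose that $\shK(\varphi_t)$ is bounded. Let $\pi:X\to B$ be a locally trivial holomorphic fiber bundle over a compact Kobayashi hyperbolic K\"ahler manifold $(B,\omega_B)$. Then
$$\int_X\varphi_t^+\,d\nu_t=\sup\varphi_t+o(t).$$
\end{theorem}

\begin{proof}
Replacing $\omega$ by $\omega_{\varphi_0}$ changes both sides by $O(1)$, so we assume $\varphi_0=0$.

We first check that $\varphi^+$, viewed as a function on $B\times\HH$, satisfies
\begin{equation}\label{eq-plus}
\ddb\varphi^+\ge-C\omega_B.
\end{equation}
A local trivialization gives holomorphic sections $\gamma_y$ of $\pi$, indexed by the points $y$ of the compact fiber. On a relatively compact open set, $\gamma_y^*\omega\le C\omega_B$ uniformly in $y$. Since $\omega+\ddb\varphi\ge0$ on $X\times\HH$, each function $(b,\zeta)\mapsto\varphi_t(\gamma_y(b))$ satisfies \eqref{eq-plus}. Their maximum $\varphi^+$ is locally Lipschitz and satisfies \eqref{eq-plus} too.

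Define
$$w(m,\zeta)=\varphi_t^+(\psi_\zeta(m)),\qquad e(m,\zeta)=|\partial_\zeta(\pi\circ\psi_\zeta)(m)|^2_{\omega_B}.$$
By \eqref{eq-plus} and Proposition \ref{prop-flow}(i), $\Delta_\zeta w\ge-C_1e$ in the sense of distributions.

Fix $\lambda<\max h$ and let $U_\lambda=\{h>\lambda\}$. This open set and the measure $\nu_0$ are preserved by $\psi_{ir}$. By Proposition \ref{prop-flow}(iii), the $\nu_0$-averages of $w(\cdot,\zeta)$ and $e(\cdot,\zeta)$ over $U_\lambda$ depend only on $t$. Call them $W_\lambda(t)$ and $e_\lambda(t)$. Then
$$G(t)=W_\lambda(t)+C_1\int_0^t(t-t')\,e_\lambda(t')\,dt'$$
is convex and continuous on $[0,\infty)$, with $G(0)=0$. Because $\varphi_0=0$, we have
$$w(m,t)\ge\varphi_t(\psi_t(m))=th(m)+O(t^2)\qquad\text{as }t\to0.$$
Hence $G'(0+)\ge\lambda$, and so
\begin{equation}\label{eq-W}
W_\lambda(t)\ge t\Big(\lambda-C_1\int_0^\infty e_\lambda\Big)\qquad\text{for all }t\ge0.
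\end{equation}

Since $B$ is compact and hyperbolic, holomorphic maps from the unit disc to $B$ have uniformly bounded derivative at the origin. Thus $e\le C_2/t^2$, and for every $T>0$,
$$\int_0^\infty e_\lambda\le T\sup_{U_\lambda\times[0,T]}e+\frac{C_2}T.$$
The continuous function $e$ vanishes on $\{h=\max h\}\times\HH$, because $\psi_\zeta$ fixes the critical points of $h$. So the supremum tends to $0$ as $\lambda\to\max h$ with $T$ fixed. Letting $T\to\infty$ afterwards, we obtain $\int_0^\infty e_\lambda\to0$ as $\lambda\to\max h$.

Theorem \ref{thm-conc} applies to $\varphi_t^+$ by \eqref{eq-sup} and \eqref{eq-plus}. As $\nu_0(U_\lambda)>0$, it gives $\int\varphi_t^+d\nu_t=W_\lambda(t)+o(t)$ for each fixed $\lambda$. Together with \eqref{eq-W}, this shows
$$\liminf_{t\to\infty}\frac1t\int\varphi_t^+\,d\nu_t\ge\max h.$$
We conclude by \eqref{eq-sup} and $\varphi_t^+\le\sup\varphi_t$.
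\end{proof}

\begin{corollary}\label{cor-hyp}
On a compact Kobayashi hyperbolic K\"ahler manifold, the K-energy is unbounded along every nontrivial smooth geodesic ray.
\end{corollary}

\begin{proof}
Otherwise Theorem \ref{thm-base} with $\pi=\mathrm{id}$ gives $I^+(\varphi_t)=o(t)$, contrary to \eqref{eq-I}.
\end{proof}

\subsection{A K\"ahler class without cscK metrics}\label{sec-example}

\subsubsection{The manifold}
Fix $n\ge4$ and the following data.
\begin{itemize}
\item A curve $\Sigma$ of genus $70$ and a line bundle $A$ of degree $8$ on it. We give $A$ a Hermitian metric whose curvature form $\theta\in2\pi c_1(A)$ is K\"ahler with $\Ric(\theta)=-\frac{69}4\theta$.
\item A curve $\Gamma$ of genus $3$ with a fixed point free involution $\iota$, and the K\"ahler form $\theta_\Gamma$ with $\Ric(\theta_\Gamma)=-\theta_\Gamma$.
\item A flat unitary line bundle $Q$ on $\Gamma$ such that $N=Q^{-1}\otimes\iota^*Q$ has infinite order. It exists because the image of $\iota^*-1$ in $\operatorname{Pic}^0(\Gamma)$ is the Prym variety, which has dimension one.
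\item A product $D$ of $n-4$ curves of genus $2$, with the K\"ahler form $\theta_D$ satisfying $\Ric(\theta_D)=-\theta_D$.
\end{itemize}
Let $B=\Sigma\times\Sigma\times D$, and write $A_1,A_2$ and $\theta_1,\theta_2$ for the pull-backs from the first two factors. Let $\jmath$ be the involution of $B\times\Gamma$ that exchanges the two copies of $\Sigma$ and acts by $\iota$ on $\Gamma$. It has no fixed point. Put $P=A_1\otimes Q$, and let
$$\tX=\PP(P\oplus\jmath^*P)\longrightarrow B\times\Gamma$$
be the bundle of lines. A point over $b$ is $[z_0:z_1]$ with $z_0\in P_b$ and $z_1\in P_{\jmath(b)}$. Sending it to the point $[z_1:z_0]$ over $\jmath(b)$ lifts $\jmath$ to a free involution of $\tX$. We define
$$X=\tX/\jmath.$$

\begin{lemma}\label{lem-aut}
$X$ has no nonzero holomorphic vector field.
\end{lemma}

\begin{proof}
A holomorphic vector field on $\tX$ projects to one on $B\times\Gamma$, which must vanish. So it is a section of $\mathcal O\oplus(P^{-1}\otimes\jmath^*P)\oplus(P\otimes\jmath^*P^{-1})$. Each of the last two summands has negative degree on one of the factors $\Sigma$, so it has no nonzero section. What remains is the generator of the action $[z_0:z_1]\mapsto[z_0:cz_1]$, and $\jmath$ reverses its sign.
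\end{proof}

\subsubsection{A one-parameter family of K\"ahler metrics}
On $\{z_0z_1\ne0\}$ put $s=\log(|z_1|^2/|z_0|^2)$. Then $\ddb s=\theta_1-\theta_2$ and $\jmath^*s=-s$. Let $p(x)=4-x^2$.

We recall the momentum construction \cite{HS,ACGT}. Let $F$ be a smooth even function on $[-1,1]$, positive in the interior, with $F(\pm1)=0$ and $F'(\pm1)=\mp p(\pm1)=\mp3$. Let $u$ be the even function with $u(0)=0$ and $u''=p/F$, and let $f$ be its Legendre transform. Thus $f$ is even, $f(0)=0$, and $f(s)=|s|+O(1)$ because $u$ is bounded. For $\varepsilon>0$, and with $x=f'(s)$, the form
\begin{align}\label{eq-ansatz}
\omega_F&=2(\theta_1+\theta_2)+\theta_D+\varepsilon\theta_\Gamma+\ddb f(s)\\
&=(2+x)\theta_1+(2-x)\theta_2+\theta_D+\varepsilon\theta_\Gamma+\frac{F(x)}{p(x)}\,i\partial s\wedge\bar\partial s\notag
\end{align}
extends to a $\jmath$-invariant K\"ahler form on $\tX$. The functions $f(s)$ of two profiles differ by a smooth function on $\tX$. The function $x$ is the moment map of the circle action, and it pushes $\omega_F^n$ forward to a multiple of $p\,dx$. The class $[\omega_F]/2\pi$ is that of
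$$\{z_0=0\}+\{z_1=0\}+2A_1+2A_2+K_D+\varepsilon K_\Gamma.$$
So it is rational when $\varepsilon$ is, and it descends to $X$.

From \eqref{eq-ansatz},
$$\Ric(\omega_F)=-\tfrac{69}4(\theta_1+\theta_2)-\theta_D-\theta_\Gamma-\ddb\log F(x).$$
For a function $G$ of $x$, one has $\tr_{\omega_F}\ddb G(x)=(FG')'/p$. Therefore
\begin{equation}\label{eq-scal}
S(\omega_F)=-\frac{69+F''(x)}{p(x)}-(n-4)-\frac1\varepsilon.
\end{equation}

For $0<\delta\le1$ we take
$$F_\delta=(1-x^2)\,q_\delta,\qquad q_\delta=\tfrac32x^2+\delta(1-x^2)\ \ge\ \delta+\tfrac12x^2.$$
Let $u_\delta$ and $f_\delta$ be the associated functions. From now on $\omega=\omega_{F_1}$ and $\rho_\delta=f_\delta(s)-f_1(s)$, so that $\omega_{\rho_\delta}=\omega_{F_\delta}$. The function $\phi_\delta=u_\delta-u_1$ satisfies
\begin{equation}\label{eq-phi}
\phi_\delta''=\frac{(1-\delta)\,p}{q_\delta\,q_1}.
\end{equation}
For $\delta<1$ it is smooth and strictly convex on $[-1,1]$. In the language of \cite{LW}, the metric $\omega_{F_\delta}$ is obtained from $\omega$ by the imaginary time flow of the convex function $\phi_\delta$ of the moment map.

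\begin{proposition}\label{prop-nocsck}
For every $\varepsilon>0$, the K-energy of $(X,[\omega])$ is bounded below, and $[\omega]$ contains no cscK metric on $X$.
\end{proposition}

\begin{proof}
We identify potentials on $X$ with $\jmath$-invariant potentials on $\tX$. Our normalized functionals take the same values on both. We have $69+F_\delta''=18p-\delta(4-12x^2)$ and $\int_{-1}^1(4-12x^2)\,dx=0$. So \eqref{eq-scal} gives
\begin{equation}\label{eq-almost}
S(\omega_{\rho_\delta})-\bar S=\frac{\delta(4-12x^2)}{4-x^2},\qquad |S(\omega_{\rho_\delta})-\bar S|\le3\delta.
\end{equation}
By Legendre duality, $\partial_\delta\rho_\delta=-(\partial_\delta u_\delta)(x)$. The even function $\partial_\delta u_\delta$ vanishes at $0$ and has second derivative $-p/q_\delta^2$. Hence
$$|\partial_\delta\rho_\delta|\le4\int_0^\infty\frac{dx}{(\delta+x^2/2)^2}\le C\delta^{-3/2}.$$
It follows that $d(0,\rho_\delta)\le2C\delta^{-1/2}$ and $|\partial_\delta\shK(\rho_\delta)|\le3C\delta^{-1/2}$. In particular $\shK(\rho_\delta)$ has a finite limit $\shK_0$ as $\delta\to0$. For any $\varphi\in\shH$, Theorem \ref{thm-known}(c) and \eqref{eq-almost} give
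$$\shK(\varphi)\ge\shK(\rho_\delta)-3\delta\big(d(\varphi,0)+2C\delta^{-1/2}\big).$$
Letting $\delta\to0$, we obtain $\shK\ge\shK_0$.

Next, $\rho_\delta=0$ on $\{s=0\}$, so $\sup\rho_\delta\ge0$. Integrating $\partial_\delta E(\rho_\delta)$ gives
$$E(\rho_\delta)=-\int_{-1}^1\phi_\delta\,p\,dx\Big/\int_{-1}^1p\,dx.$$
By \eqref{eq-phi}, $\phi_\delta(x)$ increases to $+\infty$ for each $x\ne0$ as $\delta\to0$. Thus $\sup\rho_\delta-E(\rho_\delta)\to\infty$ while $\shK(\rho_\delta)$ stays bounded. By Lemma \ref{lem-aut} and Theorem \ref{thm-known}(d), there is no cscK metric.
\end{proof}

\begin{remark}
As $\delta\to0$, $\sqrt\delta\,\phi_\delta$ converges to a positive multiple of $|x|$. The direction in which $\shK$ fails to grow is thus generated by a convex function with a corner. The rest of the proof shows that no smooth ray, symmetric or not, can take its place.
\end{remark}

\subsubsection{Two estimates for small $\varepsilon$}

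\begin{lemma}\label{lem-K}
There is a constant $K_0$, independent of $\varepsilon$, such that $\shK\ge\Ent-2nK_0I^+$ on the K\"ahler potentials of $(\tX,\omega)$.
\end{lemma}

\begin{proof}
Write $-\Ric(\omega)=\theta_\Gamma+\chi$. Over a disc in $\Gamma$, parallel unit frames of $Q$ and $\iota^*Q$ identify $\tX$ with the product of the disc and the compact manifold $X'=\PP(A_1\oplus A_2)\to B$. By \eqref{eq-ansatz}, we have $\omega=\omega'+\varepsilon\theta_\Gamma$ there, where $\omega'$ is a K\"ahler form on $X'$ that depends neither on $\varepsilon$ nor on the frames. So $\chi=-\Ric(\omega')$, and $-K_0\omega\le\chi\le K_0\omega$ with $K_0$ independent of $\varepsilon$.

Moreover $\tr_\omega\theta_\Gamma=1/\varepsilon$ is constant, so $\shJ_{\theta_\Gamma}\ge0$ by Theorem \ref{thm-known}(b). Now apply Theorem \ref{thm-known}(a) and Lemma \ref{lem-energy}.
\end{proof}

The projection $\pi:\tX\to B$ is a locally trivial holomorphic bundle with fiber $Y=\PP(Q\oplus\iota^*Q)$, and $B$ is Kobayashi hyperbolic. Below, $\varphi^+$ refers to this bundle.

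\begin{proposition}\label{prop-alpha}
For every $\beta>0$ there is $\varepsilon_0>0$ with the following property. If $0<\varepsilon\le\varepsilon_0$, there is a constant $C$ such that every K\"ahler potential $\varphi$ of $(\tX,\omega)$ satisfies
$$\int_{\tX}\exp\big(\beta(\varphi^+-\varphi)-(2\beta+1)|s|\big)\,d\nu_\omega\le C.$$
\end{proposition}

\begin{proof}
Take $\varepsilon_0$ from Lemma \ref{lem-flat} in the Appendix. Fix a fiber of $\pi$. Unit vectors in $A_1$ and $A_2$ identify its part $\{z_0z_1\ne0\}$ with the complement $N^\times$ of the zero section in $N$, and they identify $s$ with the logarithm of the squared norm. Let $dV=\theta_\Gamma\wedge i\partial s\wedge\bar\partial s$, which is invariant under $\CC^\times$. By \eqref{eq-ansatz} and Fubini's theorem, it suffices to bound the integral over $N^\times$ with respect to $dV$, uniformly in the fiber.

The function $v=\varphi+f_1(s)$ satisfies $\varepsilon\theta_\Gamma+\ddb v\ge0$ on $N^\times$. Let $M(\ell)=\max_{s=\ell}v$. By Hadamard's three circles theorem on the fibers of $N^\times\to\Gamma$, the function $M$ is convex. Also $M(\ell)=|\ell|+O(1)$, so $M$ is $1$-Lipschitz. Consequently
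$$\varphi^+=\sup_\ell\big(M(\ell)-f_1(\ell)\big)\le M(0)+C,$$
where $C$ depends only on $f_1$.

For $k\in\mathbb Z$, the function $y\mapsto v(e^{k/2}y)-M(k)$ satisfies the hypotheses of Lemma \ref{lem-flat}. Thus
$$\int_{|s-k|\le1}e^{-\beta(v-M(k))}\,dV\le C.$$
On the set $\{|s-k|\le1\}$ we have
$$\varphi^+-\varphi\le M(0)-v+f_1(s)+C\le-(v-M(k))+2|k|+C'.$$
So this set contributes at most $C''e^{-|k|}$ to the integral. Summing over $k$ proves the claim.
\end{proof}

\subsection{The K-energy along smooth rays}

\begin{theorem}\label{thm-main}
Let $X$ and $\omega$ be as in Subsection \ref{sec-example}, with $\varepsilon>0$ rational and sufficiently small. Then $X$ is projective, it has no nonzero holomorphic vector field, and $[\omega]\in2\pi H^2(X,\mathbb Q)$ contains no cscK metric. Every nontrivial smooth geodesic ray in this class satisfies
$$\lim_{t\to\infty}\shK(\varphi_t)/t>0.$$
\end{theorem}

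\begin{proof}
Projectivity follows from the rationality of the class. By Lemma \ref{lem-aut} and Proposition \ref{prop-nocsck}, only the last statement remains. Put $\beta=2nK_0+1$, with $K_0$ from Lemma \ref{lem-K}. Since $K_0$ does not depend on $\varepsilon$, we may require $\varepsilon\le\varepsilon_0(\beta)$ as in Proposition \ref{prop-alpha}.

Suppose that a nontrivial smooth ray has $\lim\shK(\varphi_t)/t\le0$. By convexity $\shK(\varphi_t)$ is non-increasing, and by Proposition \ref{prop-nocsck} it is bounded. Lift the ray to $\tX$. The lifted ray satisfies $(*)$, its K-energy is bounded, and the measures $\nu_t$ are $\jmath$-invariant. Let $R=\osc h>0$.

We first show that
\begin{equation}\label{eq-s}
\int\min(|s|,Rt)\,d\nu_t=o(t).
\end{equation}
For $k=0,1$ put
$$\ell_k=\log\frac{|z_k|^2}{|z_0|^2+|z_1|^2},\qquad w_t^k=\max(\ell_k,-Rt).$$
Each $\ell_k$ is the logarithm of the squared norm of a holomorphic section of a Hermitian line bundle. So the $w^k_t$ satisfy the hypotheses of Theorem \ref{thm-conc}. The involution $\jmath$ exchanges $w_t^0$ and $w_t^1$, so they have the same mean $a_t\le0$ with respect to $\nu_t$. Pointwise,
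$$-\log2\le\max(w^0_t,w^1_t)\le a_t+|w_t^0-a_t|+|w_t^1-a_t|.$$
Integrating and applying Theorem \ref{thm-conc}, we get $a_t=o(t)$. Since $s=\ell_1-\ell_0$, we have $\min(|s|,Rt)\le-w_t^0-w_t^1$, and \eqref{eq-s} follows.

Next, define
$$G_t=\beta(\varphi_t^+-\varphi_t)-(2\beta+1)\min(|s|,Rt).$$
On $\{|s|>Rt\}$, the function $G_t$ is bounded above independently of $t$, by \eqref{eq-sup}. On $\{|s|\le Rt\}$, Proposition \ref{prop-alpha} applies. Hence $\int e^{G_t}d\nu_\omega\le C$ for all $t$. By Jensen's inequality,
$$\Ent(\varphi_t)\ge\int G_t\,d\nu_t-\log\int e^{G_t}\,d\nu_\omega\ge\int G_t\,d\nu_t-\log C.$$
Theorem \ref{thm-base} gives $\int(\varphi_t^+-\varphi_t)\,d\nu_t=I^+(\varphi_t)+o(t)$. Together with \eqref{eq-s}, this yields
$$\Ent(\varphi_t)\ge\beta I^+(\varphi_t)-o(t).$$
Finally, Lemma \ref{lem-K}, the choice of $\beta$ and \eqref{eq-I} give
$$\shK(\varphi_t)\ge I^+(\varphi_t)-o(t)\ge t\Big(\max h-\int h\,d\nu_0\Big)-o(t).$$
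The right side tends to $+\infty$, because $h$ is not constant. This contradicts the boundedness of $\shK(\varphi_t)$.
\end{proof}

\section{Appendix}

\subsection{Plurisubharmonic functions on a flat $\CC^\times$-bundle}
Let $N$ be a flat unitary line bundle of infinite order on the compact curve $\Gamma$. Let $N^\times$, $s$ and $dV$ be as in the proof of Proposition \ref{prop-alpha}. The next lemma is a quantitative form of a classical rigidity property of such bundles (compare Grauert \cite{Gr}).

It uses the theorem of Demailly and Koll\'ar \cite[Theorem 0.2]{DK} in the following form. If plurisubharmonic functions $v_j$ converge in $L^1_{\rm loc}$ to a locally bounded plurisubharmonic function $v$, then $e^{-\beta v_j}\to e^{-\beta v}$ in $L^1_{\rm loc}$ for every $\beta>0$.

\begin{lemma}\label{lem-flat}
For every $\beta>0$ there are $\varepsilon_0,C>0$ such that
$$\int_{|s|\le1}e^{-\beta v}\,dV\le C$$
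for every continuous function $v$ on $N^\times$ with $\varepsilon_0\theta_\Gamma+\ddb v\ge0$, $v\le|s|$ and $\max_{s=0}v=0$.
\end{lemma}

\begin{proof}
Otherwise there are such functions $v_j$, with $\varepsilon_0=1/j$, whose integrals tend to $\infty$. They are locally uniformly bounded above, and they do not tend to $-\infty$ locally uniformly. Since $N^\times$ is connected, a subsequence converges in $L^1_{\rm loc}$ to a plurisubharmonic function $v\not\equiv-\infty$.

Each level set $\{s=\ell\}$ is compact, and it is foliated by the horizontal complex curves of the flat connection. The holonomy group is an infinite subgroup of the circle, so every leaf is dense in its level set. Suppose that $v$ is not identically $-\infty$ on a level set. It attains its maximum there at some point, and by the maximum principle it is constant on the leaf through that point. By upper semicontinuity it is constant on the whole level set.

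Thus $v$ is a function of $s$. On a fiber $\CC^\times$ it is radial, subharmonic and not identically $-\infty$, so it is a finite convex function of $s$. In particular $v$ is locally bounded.

Cover $\{|s|\le1\}$ by finitely many charts, and in each add to $v_j$ a local potential of $\theta_\Gamma/j$. The theorem of Demailly and Koll\'ar shows that the integrals stay bounded along the subsequence. This is a contradiction.
\end{proof}

\subsection{List of notations}

\begin{center}
\begin{tabular}{ll}
$\shH$ & space of smooth K\"ahler potentials\\
$\shK,\ \Ent,\ E,\ \shJ_\chi$ & K-energy, entropy, Monge--Amp\`ere energy, twisted energy\\
$I^+(\varphi)$ & $\sup\varphi-\int\varphi\,d\nu_\varphi$\\
$h=\dot\varphi_0$ & Hamiltonian generating the ray\\
$\nu_t$ & normalized volume form of $\omega_{\varphi_t}$\\
$\psi_\zeta$ & complex time flow of $h$\\
$J_t,\ g_t$ & complex structure and metric on $(X,\omega_{\varphi_0})$ at time $t$\\
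$\Lambda_t$ & largest eigenvalue of $g_t$ with respect to $g_0$\\
$\varphi^+$ & fiberwise maximum of $\varphi$\\
$X=\tX/\jmath$ & the counterexample\\
$s,\ x$ & logarithmic fiber coordinate and moment map on $\tX$\\
$F_\delta,\ \rho_\delta$ & profiles and potentials of the minimizing family
\end{tabular}
\end{center}

\end{document}
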